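\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{question}[proposition]{Question}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
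\newcommand{\ww}{\mathbf{w}}
\newcommand{\MovC}{\overline{\operatorname{Mov}}}
\newcommand{\MovE}{\overline{\operatorname{Mov}}^e}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\title[Calabi--Yau threefolds and Coxeter groups]{Birational automorphism groups of Calabi--Yau threefolds and Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold which satisfies the movable cone conjecture and whose minimal models have positive second Chern class. We prove that a finite index subgroup of $\Bir(X)$ embeds in a right-angled Coxeter group, and that $\Bir(X)$ is hyperbolic relative to finite extensions of the Mordell--Weil groups of its elliptic fibrations. The proofs need neither equations for $X$ nor an invariant quadratic form. They rest on the fact that the flopping walls of any Calabi--Yau threefold form a hyperplane arrangement.
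\end{abstract}

\maketitle

\section{Introduction}

According to the Kawamata--Morrison cone conjecture, the group $\Bir(X)$ of a Calabi--Yau manifold $X$ is large enough to account for all the non-polyhedral behavior of the movable cone. The conjecture does not say what kind of group this is. In the families where it has been computed, the answer involves Coxeter groups. For the varieties of \cite{CO15} and \cite{Y21}, $\Bir(X)$ is a Coxeter group up to finite groups; see also \cite{LR22}. For the complete intersections of multidegree one studied by Hoff, Stenger and Y\'a\~nez \cite{HSY22} it is not, but its elements are still words in a Coxeter system up to a permutation.

All these computations start from equations. In this paper we show that, in dimension three, a link with Coxeter groups is forced by the cone conjecture itself. We say that a Calabi--Yau threefold $X$ has \emph{positive second Chern class} if $c_2(X')\cdot D>0$ for every minimal model $X'$ of $X$ and every non-zero nef class $D$ on $X'$. The weak inequality always holds, by a theorem of Miyaoka. Equality for a semiample class occurs only if $X'$ is fibered in abelian surfaces, or is birational to a finite quotient of an abelian threefold or of the product of a K3 surface and an elliptic curve \cite{OS01}.

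\begin{theorem}\label{thm_coxeter}
Let $X$ be a Calabi--Yau threefold with positive second Chern class which satisfies the movable cone conjecture. Then a finite index subgroup of $\Bir(X)$ is the fundamental group of a compact special cube complex. In particular, a finite index subgroup of $\Bir(X)$ embeds in a right-angled Coxeter group.
\end{theorem}

The second theorem determines the large scale geometry of $\Bir(X)$. An \emph{elliptic fibration} is a fibration of a minimal model of $X$ in curves of genus one, considered up to birational equivalence. Its \emph{Mordell--Weil group} is the group of rational points of the Jacobian of the generic fiber. It acts birationally on $X$ by translations.

\begin{theorem}\label{thm_relhyp}
Let $X$ be as in Theorem \ref{thm_coxeter}. Then $\Bir(X)$ is hyperbolic relative to the infinite stabilizers of elliptic fibrations. Each such stabilizer contains the Mordell--Weil group with finite index.
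\end{theorem}

\begin{corollary}\label{cor_main}
Let $X$ be as in Theorem \ref{thm_coxeter}.
\begin{itemize}
\item[(1)] Every subgroup $\ZZ^2\subset\Bir(X)$ has a finite index subgroup consisting of translations of one elliptic fibration.
\item[(2)] $\Bir(X)$ is Gromov hyperbolic if and only if all Mordell--Weil groups have rank at most one.
\item[(3)] Every subgroup of $\Bir(X)$ is virtually abelian or has a finite index subgroup which surjects onto $\ZZ\ast\ZZ$.
\end{itemize}
\end{corollary}

For K3 surfaces and hyperk\"ahler manifolds, results in the direction of Theorem \ref{thm_relhyp} come from the invariant Lorentzian form on the N\'eron--Severi group (see \cite{KY18}, \cite{Kik24}). Kurnosov and Yasinsky \cite{KY18} extend their results to Calabi--Yau manifolds by assuming both the cone conjecture and the existence of such a form. A Lorentzian form also governs the examples of \cite{CO15} and \cite{HSY22}. A general Calabi--Yau threefold comes with no such form, and its cubic form changes under flops. We use the following statement instead. It needs no hypothesis.

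\begin{theorem}\label{thm_walls}
Let $X$ be any Calabi--Yau threefold. The ample cones of the marked minimal models of $X$ are the connected components of the complement of a locally finite family of hyperplanes in the interior of the movable cone.
\end{theorem}

The local version of Theorem \ref{thm_walls} is due to Pinkham \cite{Pin83} (see also \cite{Wem18}), and the global version is implicit in the use of Gopakumar--Vafa invariants in \cite{GHMMR23}. We include a short proof based on Koll\'ar's construction of flops \cite{Kol89}. Lonjou and Urech \cite{LU21} built cube complexes from the subvarieties modified by pseudo-automorphisms, which here are the flopping curves.

The main new geometric step is Proposition \ref{prop_key}: a birational automorphism of infinite order which fixes many of the hyperplanes has a power that is a translation of an elliptic fibration. As in \cite{Mil76}, a congruence subgroup lets us cut the movable cone along disjoint hyperplanes, one orbit at a time. This gives a hierarchy in the sense of Wise \cite{Wis21}. Proposition \ref{prop_key} lets us apply the Bestvina--Feighn combination theorem at each step, in the manner of \cite{MR08}, and this proves Theorem \ref{thm_relhyp} in Section \ref{section_structure}.

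The action on the cube complex dual to the hyperplanes need not be cocompact. In Section \ref{section_coxeter} we merge hyperplanes until each Mordell--Weil group of rank $r$ is cut in only $r$ directions, as Cooper and Futer \cite{CF19} arrange by other means for cusped $3$-manifolds. Theorem \ref{thm_coxeter} then follows from the extension of Agol's theorem \cite{Ago13} by Reyes \cite{Rey23} and Groves--Manning \cite{GM22}. Section \ref{section_examples} contains examples.

We do not prove the cone conjecture, and Theorems \ref{thm_coxeter} and \ref{thm_relhyp} are unconditional only where it is known. We refer to \cite{Xu26} for a list of known cases.

\section{Preliminaries}

\subsection{Relatively hyperbolic groups and cube complexes}

The edges of a graph have length one, and a \emph{circuit} is an embedded closed path. A graph is \emph{fine} if each edge lies in finitely many circuits of any given length. Following \cite{Bow12}, a finitely generated group $G$ is \emph{hyperbolic relative to} a set $\cP$ of finitely generated subgroups if it acts on a connected fine hyperbolic graph, with finite edge stabilizers and finitely many orbits of edges, so that $\cP$ is the set of infinite vertex stabilizers. Subgroups of members of $\cP$ are called \emph{parabolic}. Any connected graph with such an action, fine and hyperbolic or not, is equivariantly quasi-isometric to the Cayley graph coned off along these stabilizers \cite[Theorem 5.1]{CC07}.

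We use the combination theorem in the case where the flaring condition is vacuous. For spaces that are not locally compact see \cite{MR08} and \cite{KS24}.

\begin{theorem}[\cite{BF92}]\label{thm_BF}
Consider a tree of uniformly hyperbolic graphs $Y_v$, $Y_e$ whose edge graphs are uniformly quasi-isometrically embedded in the adjacent vertex graphs. Suppose that there is an $m$ such that for every $\rho$ there is an $R$ with the following property. If $e_1,\ldots,e_m$ is a path without backtracking, and $x_i,y_i\in Y_{e_i}$ satisfy $d(x_i,x_{i+1})\le\rho$ and $d(y_i,y_{i+1})\le\rho$ in the common vertex graphs, then $d(x_1,y_1)\le R$. Then the total space is hyperbolic.
\end{theorem}

Collapsing each member of a family of disjoint, connected, uniformly quasiconvex subgraphs of a hyperbolic graph to a point gives again a hyperbolic graph \cite{KR14}.

\begin{theorem}\label{thm_subgroups}
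Let $G$ be hyperbolic relative to a set $\cP$ of abelian subgroups, and let $Q\subset G$ be finitely generated.
\begin{itemize}
\item[(1)] If $Q$ is undistorted, then it is relatively quasiconvex. In that case it is hyperbolic relative to the infinite groups $Q\cap P$, and the inclusion of coned-off Cayley graphs is a quasi-isometric embedding \cite[Theorems 1.5, 9.1 and 10.1]{Hru10}.
\item[(2)] If $Q$ is relatively quasiconvex, the size of a set of cosets of $Q$ at pairwise distance at most $D$ is bounded in terms of $D$ \cite{HW09}.
\item[(3)] If $Q$ is relatively quasiconvex, $P\in\cP$ and $n$ is sufficiently divisible, then $Q'=\langle Q,\ p^n \mid p\in P\rangle$ is relatively quasiconvex. Each parabolic subgroup of $Q'$ is conjugate in $Q'$ into $Q$ or into $P$ \cite[Theorem 1.1]{MP09}.
\end{itemize}
\end{theorem}

\begin{proposition}[{\cite[Section 8]{DS05}, \cite[Section 1]{Sis13}, \cite[Section 8]{Hru10}}]\label{prop_projections}
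Let $G$ be hyperbolic relative to $\cP$ and act properly and cocompactly on a connected graph. Let $(S_P)_{P\in\cP}$ be an equivariant family of non-empty $P$-cocompact sets of vertices, with nearest point projections $\pi_P$. There is a constant $C$ such that:
\begin{itemize}
\item[(1)] If $d(\pi_Px,\pi_Py)\ge C$, every geodesic from $x$ to $y$ passes within $C$ of $\pi_Px$ and of $\pi_Py$.
\item[(2)] For every geodesic triangle, either some vertex of the graph is within $C$ of all three sides, or there is a $P$ such that each side passes within $C$ of the images of its endpoints under $\pi_P$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(3)] Let $Y$ be an orbit of a relatively quasiconvex subgroup. For every $D$ there is a $D'$ with the following property. Each point of a geodesic with endpoints within $D$ of $Y$ is either within $D'$ of $Y$, or lies on a subsegment which stays within $D'$ of some $S_P$ and has its endpoints within $D'$ of $Y$.
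\end{itemize}
\end{proposition}

Finally, let $G$ act on a set and preserve a family of partitions of it into two parts, finitely many of which separate any two points. Two partitions \emph{cross} if all four intersections of their parts are non-empty. Sageev's construction \cite{Sag95} gives an action of $G$ on a $\mathrm{CAT}(0)$ cube complex. It is proper if the number of partitions separating $x$ from $gx$ tends to infinity with $g$. It is cocompact if the families of pairwise crossing partitions have bounded size and form finitely many orbits (see \cite{HW14}).

\begin{theorem}[\cite{Rey23}, \cite{GM22}]\label{thm_special}
A group which is hyperbolic relative to virtually abelian subgroups and acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex has a finite index subgroup which is the fundamental group of a compact special cube complex.
\end{theorem}

By \cite{HaW08}, such a group has a finite index subgroup which embeds both in a right-angled Artin group and in a right-angled Coxeter group.

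\subsection{Calabi--Yau threefolds and main construction}

A \emph{Calabi--Yau threefold} is a smooth complex projective threefold $X$ with $K_X\sim0$ and $h^1(X,\cO_X)=0$. Put $V=N^1(X)_\RR$. We write $\MovC(X)$ for the closed movable cone, $\Mov(X)$ for its interior, and $\MovE(X)$ for the set of its effective classes. Let $\Gamma$ be the image of $\Bir(X)$ in $GL(V)$. The kernel of $\Bir(X)\to\Gamma$ is finite, since it preserves an ample class and $X$ has no vector fields.

\begin{conjecture}[Movable cone conjecture, \cite{Kaw97}]\label{conj_cone}
The action of $\Gamma$ on $\MovE(X)$ has a rational polyhedral fundamental domain $\Pi$.
\end{conjecture}

A \emph{chamber} is a cone $\alpha^*\Nef(X')$, where $\alpha\colon X\dashrightarrow X'$ is a marked minimal model. A \emph{wall} is a hyperplane spanned by a facet of a chamber, where the facet is required to meet $\Mov(X)$. We use the same letter $\gamma$ for a wall and for a primitive integral linear form $D\mapsto\gamma\cdot D$ defining it. The following facts are standard.

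\begin{itemize}
\item[(M1)] All minimal models of $X$ are smooth \cite{Kol89}. The chambers cover $\MovE(X)$, and an interior point of a chamber lies in no other chamber. Inside the big cone the decomposition is locally finite and locally rational polyhedral \cite{Kaw97}. A rational polyhedral cone in $\MovE(X)$ is a finite union of rational polyhedral cones, each contained in a chamber \cite{Sho96}.
\item[(M2)] An effective nef rational class on a minimal model is semiample \cite{KMM94}.
\item[(M3)] If $X_1\dashrightarrow X_2$ is the flop across a wall $\gamma$ which is non-negative on $\Nef(X_1)$, then there is an $a>0$ with $(D^3)_{X_2}=(D^3)_{X_1}-a(\gamma\cdot D)^3$ for all $D\in V$ \cite{Fri91}, \cite{Wil99}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm_walls}]
Let $B\in\Mov(X)$ be rational and let $\overline X$ be its ample model. The morphism to $\overline X$ from a minimal model on which $B$ is nef is small, because $B$ is interior to the movable cone. So $\overline X$ has Gorenstein terminal singularities. For a divisor $D$ and small rational $\varepsilon>0$, the ample model of $B+\varepsilon D$ is
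\[
\overline X(D)=\Proj_{\overline X}\bigoplus_{m\ge0}\cO_{\overline X}(mD).
\]
If $B+\varepsilon D$ is interior to a chamber, then $\overline X(D)$ is a minimal model, so it is smooth. Otherwise it is the target of a non-trivial small contraction, so it is singular.

Analytically, each singular point of $\overline X$ has an equation $x^2=h(y,z,w)$. Let $\iota$ be the involution $x\mapsto-x$. The divisor $D+\iota^*D$ is pulled back from the smooth quotient, so $\iota^*D\sim-D$ locally. Hence $\overline X(D)$ is smooth if and only if $\overline X(-D)$ is. Thus, near $B$, the union of the boundaries of the chambers is invariant under $B+D\mapsto B-D$.

Now let $\gamma$ be a wall and let $\Sigma$ be the union of the facets contained in $\gamma$. If $\Sigma$ did not contain $\gamma\cap\Mov(X)$, there would be a rational point $B\in\Mov(X)$ near which $\Sigma$ is exactly one half of $\gamma$. This contradicts the symmetry at $B$.
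\end{proof}

It follows that each chamber is the intersection of $\MovC(X)$ with one closed half-space for each wall, and that two chambers are separated by finitely many walls. \emph{From now until the end of Section \ref{section_coxeter}, $X$ has positive second Chern class and satisfies Conjecture \ref{conj_cone}.}

\begin{lemma}\label{lemma_finite}
\begin{itemize}
\item[(1)] The chambers are rational polyhedral cones contained in $\MovE(X)$. They have finite stabilizers in $\Gamma$ and form finitely many orbits.
\item[(2)] Every rational class of $\MovC(X)$ lies in a chamber.
\item[(3)] There is an integer $k\ge1$ such that each big class of $\MovC(X)$ lies on at most $k$ walls.
\end{itemize}
\end{lemma}

\begin{proof}
The stabilizer of $\Nef(X')$ preserves a lattice and the compact set $\{D\in\Nef(X')\mid c_2(X')\cdot D\le1\}$, so it is finite. By (M1), $\Pi$ is a finite union of rational polyhedral cones $\Pi_j$ contained in chambers $x_j$. An interior point of a chamber $x$ lies in some $g\Pi_j$, and then $x=gx_j$. For fixed $x$ only finitely many pairs $(g,j)$ satisfy this equation, and $x$ is the union of the corresponding cones $g\Pi_j$. This proves (1). By \cite[Proposition-Definition 4.1]{Loo14}, $\Gamma\cdot\Pi$ contains all rational points of $\MovC(X)$, which gives (2).

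A wall through a big class $B\in\MovC(X)$ contains facets arbitrarily close to $B$, so by (M1) there are finitely many such walls. Which walls contain $B$ depends only on the face of a chamber having $B$ in its relative interior. There are finitely many orbits of faces, so (3) follows.
\end{proof}

For a chamber $x$, let $A_x$ be the sum of the primitive generators of its extremal rays.

\begin{lemma}\label{lemma_face}
A convex cone $\Phi\subset\MovE(X)$ without big classes is contained in one chamber.
\end{lemma}

\begin{proof}
Suppose that a wall strictly separates $D_0,D_1\in\Phi$. Choose chambers $x_0\ni D_0$ and $x_1\ni D_1$, and let $\gamma_j$ be the walls separating them, oriented to be non-negative on $x_0$. Approximate the segment $D_t=(1-t)D_0+tD_1$ by generic segments from the interior of $x_0$ to that of $x_1$. We may assume that these all pass through the same chambers. By (M3) and the continuity of the volume,
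\[
\vol(D_t)=D_t^3+\sum_j a_j\max(0,-\gamma_j\cdot D_t)^3,\qquad a_j>0,
\]
where $D_t^3$ is computed on the model $x_0$. Each function $-\gamma_j\cdot D_t$ is non-decreasing, and one of them changes sign in $(0,1)$. So the third derivative has a positive jump, which contradicts $\vol(D_t)=0$.

Thus no wall takes both strict signs on $\Phi$. A chamber containing a point of the relative interior of $\Phi$ therefore contains $\Phi$.
\end{proof}

A \emph{cell} is a non-empty subset of $\Mov(X)$ obtained by prescribing a sign $+$, $0$ or $-$ for every wall. It is the relative interior of a face of a chamber. Let $\cG$ be the graph whose vertices are the cells, two cells being adjacent if one lies in the closure of the other. It is locally finite, and $\Gamma$ acts on it properly and cocompactly.

Let $d(\sigma,\tau)$ be the number of walls with different signs on the cells $\sigma$ and $\tau$. For a convex union of cells $U$, let $\cG(U)$ be the induced subgraph. An edge changes at most $k$ signs, and a straight segment from $\sigma$ to $\tau$ gives a path in $\cG(U)$ of length at most $2d(\sigma,\tau)$. Hence
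\begin{equation}\label{eq_undistorted}
k^{-1}d\le d_{\cG(U)}\le 2d .
\end{equation}

\begin{construction}\label{cons_regions}
There are finitely many $\Gamma$-orbits of pairs of distinct walls $\gamma,\gamma'$ which meet in $\Mov(X)$. Choose $q\ge3$ such that $\gamma\not\equiv\pm\gamma'\pmod q$ for all these pairs, and let
\[
G=\{g\in\Gamma\mid g\equiv1\bmod q\}.
\]
Distinct walls in one $G$-orbit are then disjoint in $\Mov(X)$. No element of $G$ has a root of unity other than $1$ as an eigenvalue. So $G$ is torsion-free, and an element of $G$ fixes every vector or linear form which is fixed by one of its non-zero powers.

Let $\cW_1,\ldots,\cW_s$ be the $G$-orbits of walls. A \emph{region of level $j$} is the closure in $\Mov(X)$ of a component of the complement of the walls in $\cW_1\cup\dots\cup\cW_j$. The only region of level $0$ is $\Mov(X)$, and the regions of level $s$ are the intersections of the chambers with $\Mov(X)$.

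Let $U$ be a region of level $j<s$. The walls of $\cW_{j+1}$ which meet the interior of $U$ are disjoint in $U$, so they are the edges of a tree. Its vertices $v$ correspond to the regions $U_v\subset U$ of level $j+1$. For an edge $e$ given by a wall $\gamma$ we put $U_e=U\cap\gamma$. This is the intersection of the two adjacent regions, and non-adjacent regions are disjoint.
\end{construction}

\begin{remark}\label{rem_pigeon}
We will often use the following observation. Consider a $G$-invariant family of non-empty sets of cells such that each cell belongs to finitely many members. Then the family has finitely many orbits, and the stabilizer of each member has finitely many orbits on it. In particular, the stabilizer $G_U$ of a region, of a set $U_e$, or of the intersection of a wall with $\Mov(X)$ acts cocompactly on the corresponding graph $\cG(U)$. By \eqref{eq_undistorted}, these stabilizers are finitely generated and undistorted in $G$.
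\end{remark}

\section{The structure of Bir(X)}\label{section_structure}

\subsection{Elliptic fibrations}

An elliptic fibration defines a linear form $\phi$ on $V$, the degree on the generic fiber. This form is non-negative on pseudoeffective classes and positive on big ones. By Lemma \ref{lemma_face},
\[
\Phi_\phi=\{D\in\MovE(X)\mid\phi\cdot D=0\}
\]
is a face of a chamber. Let $\Phi_\phi^+\subset\Phi_\phi$ be the convex set of classes of numerical dimension $2$. By (M2), each rational class of $\Phi^+_\phi$ defines the given fibration. So $\phi$ determines the fibration, and so does any positive multiple of $\phi$. We denote the fibration by $\phi$ too.

Let $H_\phi\in\Phi_\phi^+$ be the sum of the primitive generators of $\Phi_\phi$. It is fixed by the stabilizer $\Gamma_\phi$. Let $S_\phi$ be the set of chambers containing $H_\phi$, and call a wall a \emph{$\phi$-wall} if it contains $H_\phi$. A $\phi$-wall contains $\Phi_\phi$, and two chambers of $S_\phi$ are separated only by $\phi$-walls. Put $P_\phi=G\cap\Gamma_\phi$.

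\begin{lemma}\label{lemma_two}
If $\phi\ne\psi$, at most $k$ walls are both $\phi$-walls and $\psi$-walls.
\end{lemma}

\begin{proof}
It is enough to show that $H_\phi+H_\psi$ is big. Otherwise both classes are nef on one model by Lemma \ref{lemma_face}. Their sum then defines an elliptic fibration on whose fibers both have degree zero, so $\phi=\psi$.
\end{proof}

\begin{proposition}\label{prop_MW}
Let $\phi$ be an elliptic fibration.
\begin{itemize}
\item[(1)] The image of the Mordell--Weil group has finite index in $\Gamma_\phi$. The group $P_\phi$ is unipotent and free abelian of finite rank.
\item[(2)] For $1\ne p\in P_\phi$ there is a class $b_p\in\Phi_\phi^+$ with $(\log p)^2D=(\phi\cdot D)\,b_p$ for all $D$. Moreover $(\log p)^3=0$.
\item[(3)] For each $\phi$-wall $\gamma$ there is a homomorphism $\chi_\gamma\colon P_\phi\to\QQ$ with
\[
\gamma\cdot pD=\gamma\cdot D+\chi_\gamma(p)\,(\phi\cdot D).
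\]
The $\chi_\gamma$ span $\Hom(P_\phi,\QQ)$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $H_\phi$ is nef on $X$. Let $f\colon X\to Z$ be the morphism it defines, with generic fiber $X_\eta$, and let $A$ be ample. The chambers of $S_\phi$ are the marked minimal models of $X$ over $Z$. By \cite[Theorem 3.6]{Kaw97} they form finitely many orbits under $\Bir(X/Z)$, which contains the Mordell--Weil group with finite index. Since $\Gamma_\phi$ acts on $S_\phi$ with finite stabilizers, the first assertion follows.

Let $V_0\subset\phi^\perp$ be spanned by the prime divisors which do not dominate $Z$, so that $V/V_0=\Pic(X_\eta)\otimes\RR$. A translation acts trivially on $V/\phi^\perp$ and on $\phi^\perp/V_0$. It has finite order on $V_0$, since it permutes the finitely many prime divisors with a given proper image in $Z$. Each $p\in P_\phi$ has a power which is a translation. By Construction \ref{cons_regions}, $p$ is unipotent, and $N_p=\log p$ satisfies
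\[
N_pV\subset\phi^\perp,\qquad N_p\phi^\perp\subset V_0,\qquad N_pV_0=0 .
\]
The $N_p$ commute because translations do. This proves (1). The classes $N_pA$ span $\phi^\perp/V_0$, since translation by $t$ changes $A|_{X_\eta}$ by $\pm(\phi\cdot A)t$.

We get $N_p^3=0$ and $N_p^2D=(\phi\cdot D)b_p$ for a rational class $b_p\in V_0$. Thus
\begin{equation}\label{eq_quadratic}
p^nD=D+nN_pD+\tfrac{n^2}2(\phi\cdot D)\,b_p\qquad(n\in\ZZ).
\end{equation}
In particular $b_p\in\MovC(X)$, so $b_p\in\Phi_\phi$ by Lemma \ref{lemma_finite}(2). If $b_p=0$, then $N_p$ kills every ample class, because $\MovC(X)$ contains no line. Then $p=1$.

Suppose that $b_p$ has numerical dimension $1$. It defines a fibration over a curve which factors through $f$. A very general fiber $F$ has $K_F\sim0$ and $c_2(F)=c_2(X)\cdot F>0$, so it is a K3 surface. Replace $p$ by a power which is a translation. It induces an automorphism of $F$ of infinite order. By \eqref{eq_quadratic}, $A|_F+nN_pA|_F$ is ample for all $n\in\ZZ$, so this automorphism fixes $A|_F$. This is impossible on a K3 surface, and (2) follows.

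Finally, a $\phi$-wall $\gamma$ vanishes on every $b_p$. By polarization, $\gamma\circ N_pN_{p'}=0$ for all $p,p'\in P_\phi$. Hence $\gamma\circ N_p$ vanishes on $V_0$ and on all $N_{p'}A$, so it is a multiple $\chi_\gamma(p)\phi$ of $\phi$. If $\chi_\gamma(p)=0$ for all $\phi$-walls, then no wall separates a chamber $x\in S_\phi$ from $px$, and so $p=1$.
\end{proof}

By (2), a non-trivial element of $P_\phi$ determines $\phi$. In particular, its centralizer in $G$ is $P_\phi$.

\begin{proposition}\label{prop_key}
A non-trivial subgroup $K\subset G$ which fixes each of $k+1$ distinct walls is contained in some $P_\phi$.
\end{proposition}

\begin{proof}
It suffices to show that each $1\ne g\in K$ lies in some $P_\phi$. Then $K$ is unipotent, hence nilpotent by Kolchin's theorem, and it lies in the centralizer of a non-trivial central element.

Let $A$ be very ample and put $L_n=A+g^nA$. For each of the $k+1$ walls $\gamma$ we have $\gamma\cdot L_n=2\gamma\cdot A$. Let $R$ bound the absolute values of these numbers. Choose a chamber $x$ containing $L_n$, with primitive generators $H_i$, and write
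\[
L_n=\sum_i t_iH_i\quad(t_i\ge0),\qquad B=\sum_{t_i>R}H_i .
\]
For each of our walls, the integers $\gamma\cdot H_i$ are all non-negative or all non-positive. So $\gamma\cdot H_i=0$ whenever $t_i>R$. Thus $B$ lies on $k+1$ walls and is not big.

Let $\nu\le2$ be the numerical dimension of $B$, and let $\theta_n=B^\nu\cdot A_x^{2-\nu}$, computed on the model $x$. This is a non-zero integral linear form on $V$ which is non-negative on pseudoeffective classes. It vanishes on $B$, hence on each $H_i$ with $t_i>R$. Therefore
\[
\theta_n\cdot A+\theta_n\cdot g^nA\le R\,\theta_n\cdot A_x\le R\,A_x^3 .
\]
The right-hand side is bounded, because there are finitely many orbits of chambers. So $\theta_n$ and $\theta_n\circ g^n$ both range over a finite set. Comparing two values of $n$ for which both agree, we find that a power of $g$, and hence $g$, fixes some $\theta=\theta_n$. We now work on the corresponding model.

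If $\nu=0$, then $\theta$ is positive on all non-zero pseudoeffective classes. So $g$ has finite order, a contradiction.

Suppose that $\nu=1$. Then $B$ defines a fibration over a curve whose general fiber $F$ is a K3 surface, and $\theta$ is proportional to $F\cdot A_x$. From $\theta\cdot gF=0$ we see that $g$ preserves this fibration. It has finite order on the span $V_1$ of the components of the fibers, so it acts trivially there. As $h^1(F,\cO_F)=0$, the space $V_1$ is the kernel of the restriction to $F$. The classes $g^nA|_F$ are integral and effective of the same degree, so two of them coincide. Hence $g^mA=A+v$ for some $m>0$ and $v\in V_1$. Then $A+nv=g^{mn}A$ is movable for all $n\in\ZZ$, so $v=0$. Again $g$ has finite order, a contradiction.

So $\nu=2$, and $\theta$ is a positive multiple of the form $\phi$ of the elliptic fibration defined by $B$.
\end{proof}

\subsection{Relative hyperbolicity}

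Let $T_\phi$ be the set of cells whose closure meets $\Phi^+_\phi$. Identifying a chamber with its interior, we have $S_\phi\subset T_\phi$. Each cell belongs to finitely many $T_\phi$, since its closure has finitely many faces. By Remark \ref{rem_pigeon}, there are finitely many orbits of elliptic fibrations, and $T_\phi$ lies within a uniformly bounded distance of $S_\phi$.

Let $\hG$ be obtained from $\cG$ by adding a vertex $\phi$ for each elliptic fibration and joining it to all cells of $T_\phi$. For a convex union of cells $U$, let $\hG(U)$ be the subgraph induced on the cells in $U$ and the new vertices adjacent to them.

\begin{lemma}\label{lemma_fine}
The cells on a circuit of $\hG$ of length $n$ have $d$-diameter bounded in terms of $n$. In particular, $\hG$ is fine.
\end{lemma}

\begin{proof}
Let $d_\phi(\sigma,\tau)$ be the number of $\phi$-walls with different signs on $\sigma$ and $\tau$. On $S_\phi$ we have $d=d_\phi$, and $d_\psi\le k$ for $\psi\ne\phi$ by Lemma \ref{lemma_two}. Hence there is a $C\ge k$ such that $d\le d_\phi+C$ and $d_\psi\le C$ on $T_\phi$.

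Suppose that a circuit of length $n$ passes through $\phi$, with neighbors $\sigma$ and $\tau$. The rest of the circuit joins $\sigma$ to $\tau$ and avoids $\phi$. So $d_\phi(\sigma,\tau)\le Cn$, and $d(\sigma,\tau)\le C(n+1)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemma_cusp}
Let $U$ be a non-empty convex union of cells which is closed in $\Mov(X)$.
\begin{itemize}
\item[(1)] The cells of $T_\phi$ in $U$, if there are any, span a connected subgraph of $\cG$.
\item[(2)] If a non-trivial $p\in P_\phi$ preserves $U$, then $\phi$ is a vertex of $\hG(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be two such cells. Choose $B\in\sigma$, $B'\in\sigma'$, and $H,H'\in\Phi_\phi^+$ in the respective closures. For $\varepsilon>0$ the segment $[H+\varepsilon B,H'+\varepsilon B']$ joins $\sigma$ to $\sigma'$ inside $U$. Only finitely many cells meet these segments, since only the $d(\sigma,\sigma')$ differing signs can vary. For small $\varepsilon$, the closure of each cell met by the segment therefore meets $[H,H']\subset\Phi^+_\phi$. This proves (1).

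For (2), take $B\in U$. By \eqref{eq_quadratic}, $b_p$ lies in the closure of $U$, so $b_p+\varepsilon B\in U$. Finitely many walls strictly separate $b_p$ from $B$. So for small $\varepsilon$ this class lies in a fixed cell, which belongs to $T_\phi$.
\end{proof}

\begin{proposition}\label{prop_hyperbolic}
For every region $U$, the graph $\hG(U)$ is hyperbolic.
\end{proposition}

\begin{proof}
We use descending induction on the level. At level $s$ the graph is finite. Let $U$ have level $j<s$. Consider the tree of graphs with vertex graphs $\hG(U_v)$ and edge graphs $\hG(U_e)$ given by Construction \ref{cons_regions}. We check the hypotheses of Theorem \ref{thm_BF}. All constants will be uniform by Remark \ref{rem_pigeon}.

By induction and Lemma \ref{lemma_fine}, $\hG(U_v)$ is hyperbolic and fine. By Lemma \ref{lemma_cusp}(2), $G_{U_v}$ is therefore hyperbolic relative to the non-trivial groups $P_\phi\cap G_{U_v}$. Likewise, the infinite vertex stabilizers of $\hG(U_e)$ are the non-trivial groups $P_\phi\cap G_{U_e}$. If $e$ is adjacent to $v$, then $G_{U_e}$ is a subgroup of $G_{U_v}$, because no element of $G$ exchanges the sides of a wall. It is undistorted by \eqref{eq_undistorted}. By Theorem \ref{thm_subgroups}(1), $\hG(U_e)$ is hyperbolic and quasi-isometrically embedded in $\hG(U_v)$.

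Put $m=k+1$. Let $\rho$, $e_i$, $x_i$, $y_i$ be as in Theorem \ref{thm_BF}, and let $\gamma_1,\ldots,\gamma_m$ be the corresponding distinct walls. Below, ``bounded'' means bounded in terms of $\rho$. Join $x_i$ to $y_i$ by a geodesic $\lambda_i$ of $\hG(U_{e_i})$. In their common vertex graph, $\lambda_i$ and $\lambda_{i+1}$ are embedded quasi-geodesics at bounded Hausdorff distance.

We claim that each cell $z$ of $\lambda_i$ which is far enough from the endpoints is at bounded $d$-distance from a cell of $\lambda_{i+1}$. We may assume that $z\notin\lambda_{i+1}$. Starting at $z$, follow $\lambda_i$ in each of the two directions for a large bounded length, and then take a shortest path to $\lambda_{i+1}$. The two paths so obtained meet only in $z$. Together with a bounded part of $\lambda_{i+1}$ they contain a circuit of bounded length through $z$ and through an edge of $\lambda_{i+1}$. Every edge has a cell as an endpoint, so the claim follows from Lemma \ref{lemma_fine}.

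Applying the claim $m-1$ times, we see that all but a bounded number of the cells $z$ of $\lambda_1$ are at bounded $d$-distance from a cell in each $\gamma_i$. The tuples $(z,U,\gamma_1,\ldots,\gamma_m)$ with this property fall into a finite set of $G$-orbits which depends only on $\rho$. So these cells lie in a bounded number of orbits of the group $K\subset G_U$ fixing all $\gamma_i$. By Proposition \ref{prop_key} and Lemma \ref{lemma_cusp}(2), $K$ is trivial or fixes a vertex of $\hG(U_{e_1})$. Hence each orbit $Kz$ has finite diameter in $\hG(U_{e_1})$. This diameter depends only on the $G$-orbit of the tuple, so it is bounded. Thus the geodesic $\lambda_1$ has bounded length, and the total space is hyperbolic by Theorem \ref{thm_BF}.

The total space maps onto $\hG(U)$. The preimage of a cell is a vertex or an edge. By Lemma \ref{lemma_cusp}(1), the preimage of a vertex $\phi$ projects isomorphically onto a subtree of the underlying tree, so it is isometrically embedded. Collapsing these preimages gives $\hG(U)$ up to quasi-isometry, and so $\hG(U)$ is hyperbolic.
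\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_relhyp}]
The group $\Bir(X)$ acts on $\hG$ with finite edge stabilizers and finitely many orbits of edges. This graph is fine by Lemma \ref{lemma_fine} and hyperbolic by Proposition \ref{prop_hyperbolic}. Cells have finite stabilizers, and the stabilizers of the vertices $\phi$ are described by Proposition \ref{prop_MW}(1).
\end{proof}

\section{Embedding Bir(X) in a Coxeter group}\label{section_coxeter}

In this section we consider only elliptic fibrations with $P_\phi\ne1$. The group $G$ is hyperbolic relative to these $P_\phi$. Let $\cC$ be the graph whose vertices are the chambers and whose edges are the flops. Its metric is $d$, and a geodesic crosses each wall at most once.

For a chamber $x$, let $\pi_\phi(x)\in S_\phi$ be the chamber containing $H_\phi+\varepsilon A_x$ for small $\varepsilon>0$. It has the sign of $x$ on the $\phi$-walls and the sign of $H_\phi$ on the others. Hence $\pi_\phi$ is the nearest point projection to $S_\phi$, and
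\[
d(\pi_\phi x,\pi_\phi y)=d_\phi(x,y).
\]
The map $\pi_\phi$ is constant on every geodesic from $x$ to $\pi_\phi(x)$. By Lemma \ref{lemma_two}, $\pi_\phi(S_\psi)$ has diameter at most $k$ for $\psi\ne\phi$.

Let $|\gamma|$ be the set of chambers with a facet on the wall $\gamma$, and let $P_{\phi,\gamma}=P_\phi\cap G_\gamma$. If $\gamma$ is a $\phi$-wall, then $\pi_\phi|\gamma|\subset|\gamma|$.

\begin{lemma}\label{lemma_carrier}
There is a constant $C\ge k$, satisfying Proposition \ref{prop_projections}, with the following property. If $P_{\phi,\gamma}\ne1$, then $\pi_\phi|\gamma|$ lies in the $C$-neighborhood of $|\gamma|$ and is a finite union of $P_{\phi,\gamma}$-orbits. Such pairs $(\gamma,\phi)$ form finitely many $G$-orbits.
\end{lemma}

\begin{proof}
Perturbing a straight segment in $\gamma\cap\Mov(X)$, we see that any two chambers of $|\gamma|$ are joined by a geodesic which stays within $k$ of $|\gamma|$. The set $\pi_\phi|\gamma|$ is invariant under $P_{\phi,\gamma}$, so it is unbounded. By Proposition \ref{prop_projections}(1), each of its points is uniformly close to such a geodesic, and hence to $|\gamma|$. The other assertions follow from Remark \ref{rem_pigeon}.
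\end{proof}

Let $r$ be the rank of $P_\phi$. By Proposition \ref{prop_MW}(3) we can choose $\phi$-walls $\beta_1,\ldots,\beta_r$ whose characters $\chi_1,\ldots,\chi_r$ form a basis of $\Hom(P_\phi,\QQ)$. We do this for one $\phi$ in each $G$-orbit and transport the characters by $G$. The functions
\[
u_i(x)=\frac{\beta_i\cdot A_x}{\phi\cdot A_x}
\]
satisfy $u_i(px)=u_i(x)+\chi_i(p)$, so they define a quasi-isometry $u\colon S_\phi\to\RR^r$. The walls in $P_\phi\beta_i$ cut $S_\phi$ at equally spaced values of $u_i$.

Call $\gamma$ \emph{good for $\phi$} if it is a $\phi$-wall and $\chi_\gamma$ is a non-zero multiple of some $\chi_i$. Call it \emph{bad for $\phi$} if it is not good and $P_{\phi,\gamma}\ne1$. There is a constant $c>0$ such that any two chambers $x,y$ are separated by at least $c\,d_\phi(x,y)-c^{-1}$ walls which are good for $\phi$.

\begin{construction}\label{cons_clusters}
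Let $M$ bound the number of walls $\gamma$ such that $|\gamma|$ meets the union of two given balls of radius $3C$. Fix $L\ge3C$ with $cL/2\ge M+c^{-1}$. To each $G$-orbit of bad pairs $(\gamma,\phi)$ we assign a positive integer $n$. A \emph{cluster} is a class of the equivalence relation on walls generated by
\[
\gamma\sim p^n\gamma\qquad(\gamma\text{ bad for }\phi,\ p\in P_\phi).
\]
The stabilizer $G_\ww$ of the cluster $\ww$ of $\gamma$ is generated by $G_\gamma$ and by these elements $p^n$, where $\phi$ runs through finitely many representatives modulo $G_\gamma$. It acts cocompactly on $|\ww|=\bigcup_{\gamma'\in\ww}|\gamma'|$. We choose the integers $n$ one after another, so divisible that the following hold.
\begin{itemize}
\item[(a)] If $\gamma$ is bad for $\phi$ and $p^n\gamma\ne\gamma$, then $\pi_\phi|\gamma|$ and $\pi_\phi|p^n\gamma|$ are at distance at least $L+4C$.
\item[(b)] Each $G_\ww$ is relatively quasiconvex. Each group $G_\ww\cap P_\phi$ is trivial, or equal to some $\ker\chi_i$, or of finite index in $P_\phi$.
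\end{itemize}
Property (a) can be achieved by Lemma \ref{lemma_carrier}, because $P_\phi/P_{\phi,\gamma}$ is torsion-free. For (b) we apply Theorem \ref{thm_subgroups}(3) repeatedly, starting from the undistorted subgroup $G_\gamma$. Up to conjugation in $G_\ww$, a non-trivial group $G_\ww\cap P_\phi$ then has finite index in $P_\phi$ or equals $P_{\phi,\gamma}$. In the second case it has finite index if $\gamma$ is bad for $\phi$, and it is some $\ker\chi_i$ if $\gamma$ is good.

Each cluster defines a partition of the set of chambers into two parts. Two chambers lie in the same part if an even number of walls of the cluster separate them.
\end{construction}

\begin{lemma}\label{lemma_chain}
Let $\gamma\ne\gamma'$ belong to the same cluster. Then $\gamma$ is bad for some $\phi$ such that $d_\phi(x,y)\ge L$ for all $x\in|\gamma|$ and $y\in|\gamma'|$.
\end{lemma}

\begin{proof}
Take a shortest chain $\gamma=\gamma_0,\ldots,\gamma_l=\gamma'$ of generating relations, where the $i$-th step uses the fibration $\phi_i$. Then $\phi_i\ne\phi_{i+1}$. Write $\pi_i=\pi_{\phi_i}$ and fix $y\in|\gamma'|$. We show by descending induction that $\pi_i(y)$ is within $4C$ of $\pi_i|\gamma_i|$. This is clear for $i=l$.

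Let $i<l$ and put $z=\pi_i(y)$. The set $|\gamma_i|$ comes within $C$ of $S_{\phi_i}$, and $\pi_{i+1}(S_{\phi_i})$ has diameter at most $C$. So $\pi_{i+1}(z)$ is within $2C$ of $\pi_{i+1}|\gamma_i|$, and hence within $3C$ of $|\gamma_i|$. By (a) and the induction hypothesis, $d_{\phi_{i+1}}(y,z)\ge L-2C\ge C$. By Proposition \ref{prop_projections}(1), a geodesic from $y$ to $z$ passes within $4C$ of $|\gamma_i|$. Since $\pi_i$ equals $z$ on this geodesic, $z$ is within $4C$ of $\pi_i|\gamma_i|$.

The case $i=1$ and (a) prove the lemma with $\phi=\phi_1$.
\end{proof}

\begin{proposition}\label{prop_proper}
The number of clusters whose partition separates two chambers $x,y$ tends to infinity with $d(x,y)$.
\end{proposition}

\begin{proof}
Fix a geodesic from $x$ to $y$. Call a wall crossed by it \emph{single} if the geodesic crosses no other wall of the same cluster. It suffices to bound $d(x,y)$ in terms of the number $N$ of single walls. Call $\phi$ \emph{long} if $d_\phi(x,y)\ge L$. By Lemma \ref{lemma_chain}, a crossed wall which is not single is bad for some long fibration.

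Let $\phi\ne\psi$ be long. Since $d_\psi(x,y)\ge3C$ and $d_\psi(\pi_\phi x,\pi_\phi y)\le C$, one of the endpoints, say $x$, satisfies $d_\psi(x,\pi_\phi x)\ge C$. A geodesic from $x$ to $\pi_\phi x$ then passes within $C$ of $S_\psi$. So $\pi_\phi(S_\psi)$ lies in the ball of radius $2C$ around $\pi_\phi x$. If a $\phi$-wall $\gamma$ is good or bad for $\psi$, then $|\gamma|$ comes within $C$ of $S_\psi$. Applying $\pi_\phi$, we see that $|\gamma|$ comes within $3C$ of $\pi_\phi x$.

Thus at most $M$ of the $\phi$-walls are good or bad for any other long fibration. The remaining crossed walls which are good for $\phi$ are single, and there are at least $\frac c2d_\phi(x,y)$ of them. Different long fibrations give different such walls. Hence
\[
\sum_{\phi\text{ long}}d_\phi(x,y)\le 2N/c .
\]
In particular, the number of long fibrations is bounded in terms of $N$. Finally, if a crossed wall $\gamma$ is bad for a long $\phi$, then $|\gamma|$ comes within $d_\phi(x,y)+C$ of $\pi_\phi x$ by Lemma \ref{lemma_carrier}. So the number of crossed walls which are not single is bounded in terms of $N$ as well.
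\end{proof}

\begin{proposition}\label{prop_cocompact}
The families of clusters with pairwise crossing partitions have bounded size and form finitely many $G$-orbits.
\end{proposition}

\begin{proof}
We say ``near'' for a distance which is bounded in terms of the bounds fixed earlier in the argument, independently of the clusters, fibrations and chambers involved.

The group $G_\ww$ is finitely generated, so a bounded neighborhood of $|\ww|$ is connected. If $|\ww|$ and $|\ww'|$ are far apart, each of them therefore lies in one part of the partition of the other. No edge of $\cC$ leaves the intersection of the two remaining parts, so this intersection is empty. Hence crossing clusters are near each other. By (b) and Theorem \ref{thm_subgroups}(2), families of pairwise crossing clusters have bounded size. It remains to find a chamber near all members of such a family.

By (b) and Remark \ref{rem_pigeon}, the set of chambers of $S_\phi$ within a given distance of $|\ww|$ is empty, or its image under $u$ is at bounded Hausdorff distance from a point, from a hyperplane $\{u_i=\text{const}\}$, or from $\RR^r$. We call this subset of $\RR^r$ the \emph{trace} of $\ww$.

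A geodesic with endpoints near $|\ww|$ stays near $|\ww|$. Indeed, by Proposition \ref{prop_projections}(3) we may assume that it stays near some $S_\phi$. If the trace is a point or $\RR^r$, there is nothing to prove. If it is a hyperplane $\{u_i=\text{const}\}$, then $u_i\circ\pi_\phi$ has bounded variation along the geodesic, because each wall of $P_\phi\beta_i$ is crossed at most once.

Given three chambers $x_1,x_2,x_3$, apply Proposition \ref{prop_projections}(2) to a geodesic triangle with these vertices. In the first case, let $\mu$ be a chamber near all three sides. In the second case, choose $\mu\in S_\phi$ with $u(\mu)$ near the coordinatewise median of the three points $u(\pi_\phi x_j)$. If two of the $x_j$ are near $|\ww|$, then so is $\mu$. In the first case this follows from the previous paragraph. In the second case that paragraph shows that two of the points $u(\pi_\phi x_j)$ are near the trace, and then so is the median.

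Now let $\ww_1,\ldots,\ww_l$ be pairwise near, with $l\ge3$. By induction on $l$, for $j=1,2,3$ there is a chamber $x_j$ near all $|\ww_i|$ with $i\ne j$. Then $\mu$ is near every $|\ww_i|$. As $l$ is bounded, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_coxeter}]
By Propositions \ref{prop_proper} and \ref{prop_cocompact}, $G$ acts properly and cocompactly on the $\mathrm{CAT}(0)$ cube complex associated with the clusters. So does its preimage in $\Bir(X)$, which has finite index. This preimage is hyperbolic relative to virtually abelian subgroups by Theorem \ref{thm_relhyp}. We conclude by Theorem \ref{thm_special}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
In a relatively hyperbolic group every subgroup $\ZZ^2$ is parabolic, and a group which is hyperbolic relative to virtually cyclic subgroups is hyperbolic \cite{Osi06}. Since hyperbolic groups contain no $\ZZ^2$, Theorem \ref{thm_relhyp} gives (1) and (2). Every subgroup of a right-angled Artin group is abelian or surjects onto $\ZZ\ast\ZZ$ \cite{AM15}, so Theorem \ref{thm_coxeter} gives (3).
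\end{proof}

\section{Examples}\label{section_examples}

\subsection{Positive second Chern class}

Let $X\subset(\PP^n)^m$ be a general complete intersection of $n+1$ divisors of multidegree $(1,\ldots,1)$. It is a threefold for $(n,m)=(4,2)$, $(2,3)$ and $(1,5)$. By \cite{Wang21}, it satisfies Conjecture \ref{conj_cone} and all its minimal models are of the same type. Their nef cones are spanned by the hyperplane classes $H_i$, and $c_2\cdot H_i$ equals $50$, $36$ and $24$, respectively. So our theorems apply. By \cite{HSY22}, the chambers are those of the Tits cone of a Coxeter group $\langle t_1,\ldots,t_m\rangle$.

\begin{example}[$n=2$ and $m=3$]
The chambers containing $H_1$ are indexed by the infinite dihedral group $\langle t_2,t_3\rangle$. By Proposition \ref{prop_MW}(1), the fibration $X\to\PP^2$ has Mordell--Weil rank one, and the same holds for all elliptic fibrations. So $\Bir(X)$ is hyperbolic. This agrees with \cite{HSY22}, where it is shown to be free of rank three up to a finite kernel.
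\end{example}

\begin{example}[$n=1$ and $m=5$]
This case is excluded from the description of $\Bir(X)$ as a free group in \cite{HSY22}. The elliptic fibrations are the projections of the minimal models to two factors. The chambers containing $H_1+H_2$ are indexed by $\langle t_3,t_4,t_5\rangle$, the affine Weyl group of type $\widetilde A_2$. Hence all Mordell--Weil groups have rank two. So $\Bir(X)$ is not virtually free, and it is hyperbolic relative to subgroups which are virtually $\ZZ^2$. Here the $\phi$-walls have three directions while $P_\phi$ has rank two. One direction is bad, and Construction \ref{cons_clusters} removes it.
\end{example}

\subsection{Non-positive second Chern class}

\begin{example}
Let $E$ be the elliptic curve with an automorphism $\omega$ of order three fixing the origin, and let $X$ be the crepant resolution of $E^3/\langle\omega\rangle$. The second Chern class vanishes on the classes pulled back from the quotient. The group $SL_3(\ZZ)$ acts faithfully on $X$. It is not virtually abelian, and all its finite index subgroups have finite abelianization. So Corollary \ref{cor_main}(3), and with it the conclusion of Theorem \ref{thm_coxeter}, fails for $X$.
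\end{example}

Our proof uses the finiteness of the stabilizers of chambers, and so it leaves open the case of fibrations in abelian surfaces.

\begin{question}
Let $X$ be a Calabi--Yau threefold satisfying Conjecture \ref{conj_cone} which is not birational to a finite quotient of an abelian threefold or of the product of a K3 surface and an elliptic curve. Is $\Bir(X)$ hyperbolic relative to stabilizers of fibrations in abelian varieties?
\end{question}

\end{document}
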